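\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corr}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\pt{\partial}
\def\V{\mathcal V}
\def\F{\mathcal F}
\DeclareMathOperator\Ric{Ric}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}

\begin{document}
\title[Einstein metrics at infinity: real analyticity]{Cheng--Yau and Poincar\'e--Einstein metrics:\\ real analyticity at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the boundary expansion of the Cheng--Yau metric of a strictly pseudoconvex domain converges near every point where the boundary is real analytic. This settles the local convergence problem left open by Han and Jiang. We also show that the Fefferman--Graham expansion of a Poincar\'e--Einstein metric of dimension at least five converges wherever the conformal infinity is real analytic. Both results give unique continuation from a single point at infinity.
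\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\subset\C^n$, $n\geq2$, be a bounded strictly pseudoconvex domain with smooth boundary. We consider the strictly plurisubharmonic solution $\phi$ of
\begin{equation}\label{CY}
\left\{\begin{array}{rcll}
\det(\phi_{i\bar j})&=&e^{(n+1)\phi}&\text{in }\Omega,\\
\phi&=&+\infty&\text{on }\pt\Omega.
\end{array}\right.
\end{equation}
This problem was studied formally by Fefferman \cite{Fef} and solved by Cheng and Yau \cite{CY}, and $\phi_{i\bar j}$ is the complete K\"ahler--Einstein metric of $\Omega$. Lee and Melrose \cite{LM} proved that, for a defining function $\rho$ which is positive in $\Omega$, there is an asymptotic expansion
\begin{equation}\label{LM}
e^{-\phi}\sim\rho\sum_{k\geq0}\eta_k\,(\rho^{n+1}\log\rho)^k,\qquad \eta_k\in C^\infty(\overline\Omega),
\end{equation}
which may be differentiated term by term.

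It is natural to ask whether \eqref{LM} converges where the boundary is real analytic. The difficulty is that the coefficient of $\rho^{n+2}$ is not determined by the local geometry: it depends on the whole of $\Omega$. Han and Jiang \cite{HJ} proved convergence when all of $\pt\Omega$ is real analytic. When only a portion of it is, they obtained Gevrey type estimates for the tangential derivatives. They also found a counterexample for a model linearized equation, which led them to suggest that there is no local convergence theorem for \eqref{CY}. Our first result shows that there is one.

\begin{thm}\label{thm-CY}
Suppose that $\pt\Omega$ is real analytic near a point $o$, and let $\rho$ be a real analytic defining function near $o$. Then there is a function $F$, real analytic near $(o,0)\in\C^n\times\R$, such that
\[
e^{-\phi(z)}=\rho(z)\,F\big(z,\rho(z)^{n+1}\log\rho(z)\big)
\]
for all $z\in\Omega$ near $o$.
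\end{thm}

The same question arises in conformal geometry. Let $\overline M$ be a compact $(n+1)$-manifold with boundary. We call a smooth metric $g$ on the interior \emph{Poincar\'e--Einstein} if $\Ric(g)=-ng$ and, for a smooth defining function $\rho$, the tensor $\rho^2g$ extends to a $C^2$ metric on $\overline M$ which induces a smooth metric $\gamma$ on $\pt M$. The conformal class of $\gamma$ is the conformal infinity of $g$. By Chru\'sciel, Delay, Lee and Skinner \cite{CDLS}, there are collar coordinates, $C^1$ up to the boundary, in which
\begin{equation}\label{FG}
g=r^{-2}(dr^2+g_r),\qquad g_r|_{r=0}=\gamma,
\end{equation}
and $g_r$ is a smooth function of $r$, $r^n\log r$ and the boundary point. Its Taylor series is the Fefferman--Graham expansion \cite{FG}. The coefficient $g_{(n)}$ of $r^n$ is again nonlocal.

If both $\gamma$ and $g_{(n)}$ are real analytic then the series converges, by work of Fefferman and Graham \cite{FG}, Kichenassamy \cite{Kic} and Rendall \cite{Ren}. These results do not say whether the tensor $g_{(n)}$ of a given complete metric is real analytic. For $n=3$, Anderson \cite{And1,And2} proved analyticity up to the boundary using the Bach equation, and Helliwell \cite{Hel} extended that approach to obtain H\"older and smooth regularity in higher even dimensions. To our knowledge, convergence has remained open for $n\geq4$.

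\begin{thm}\label{thm-PE}
Let $g$ be a Poincar\'e--Einstein metric with $n\geq4$, and suppose that $\gamma$ is real analytic in coordinates $x$ centred at $o\in\pt M$. Then there is a symmetric matrix valued function $F$, real analytic near $0\in\R^{n+2}$, such that
\[
g_r(x)=F(x,r,r^n\log r)
\]
for small $x$ and small $r>0$. If $n$ is odd, then $F$ may be taken independent of its last variable.
\end{thm}

These theorems have the following consequences for unique continuation.

\begin{corr}\label{cor-CY}
Let $\Omega,\Omega'$ be bounded strictly pseudoconvex domains with smooth boundary, and let $\phi,\phi'$ be their solutions of \eqref{CY}. Suppose that the domains coincide near a boundary point $o$, and that the boundary is real analytic near $o$. If $\phi-\phi'=O(|z-o|^k)$ as $z\to o$ for every $k$, then $\Omega=\Omega'$.
\end{corr}

\begin{corr}\label{cor-PE}
Let $g,g'$ be Poincar\'e--Einstein metrics with $n\geq4$ and with the same connected real analytic boundary $(\pt M,\gamma)$. If $g_{(n)}$ and $g'_{(n)}$ agree to infinite order at one point, then $g$ and $g'$ are isometric near infinity.
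\end{corr}

When $g_{(n)}=g'_{(n)}$ everywhere, the conclusion of Corollary \ref{cor-PE} holds without analyticity, by Biquard \cite{Biq} and Anderson and Herzlich \cite{AH}.

Our approach comes from the proof by Lotay and Wei \cite{LW} that the Laplacian flow of closed $\mathrm G_2$ structures is real analytic, which follows Bando \cite{Ban} and Kotschwar \cite{Kot}. Their idea is to collect all derivatives up to order $N$ in one sum with factorial weights, and to bound this sum using the maximum principle and a single inequality whose constants do not depend on $N$. Here the unknown $v$ is the difference between the solution and an analytic approximation to it, and the key estimate is
\begin{equation}\label{key}
\sum_{k=0}^N\frac{\tau^k}{k!}\,\|J(V^kv)\|_\mu\leq C\qquad\text{for all }N.
\end{equation}
In \eqref{key}, $J$ is the $2$-jet in a frame adapted to the geometry at infinity, $\|\cdot\|_\mu$ is a weighted H\"older norm, and $V$ is a vector field tangent to the boundary.

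In \cite{Kot,LW} the $k$th term is localized by a power of a cut-off function. This is not suited to \eqref{CY}, where one derivative in the Reeb direction counts as two derivatives in the contact directions. We instead put the cut-off into the contact Hamiltonian of $V$, and we choose it to be a polynomial. Then $V$ is real analytic on a closed cylinder, preserves the structure at infinity, and vanishes on the artificial boundary of the cylinder. These three properties are all that the estimate needs.

Two further ideas from earlier work enter. Pulling an equation back by a family of diffeomorphisms is the parameter trick of Angenent \cite{Ang} and of Escher, Pr\"uss and Simonett \cite{EPS}. Contact vector fields appear as the first step in Tartakoff's localization of high powers of the Reeb field \cite{Tar}, and Theorem \ref{thm-CY} can be seen as a nonlinear relative of the local analytic hypoellipticity theorems of Treves \cite{Tre} and Tartakoff.

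\section{Preliminaries}\label{sec:prelim}

We fix a notation which covers both problems. Let $y=(t,x)\in\R\times\R^d$ and $D=t\pt_t$. A function of $y$ is called \emph{analytic} if it is real analytic in a neighbourhood of the origin, including $t=0$. Let $X_1,\dots,X_d$ be an analytic frame near $0\in\R^d$, with weights $m_1,\dots,m_d$, in one of the following two cases.
\begin{itemize}
\item[(R)] $X_j=\pt/\pt x^j$ and $m_j=1$ for all $j$.
\item[(C)] $X_1,\dots,X_{d-1}$ span a contact distribution $H$ and have weight $1$, while $m_d=2$.
\end{itemize}
Put $\ell=m_d$ and
\[
e_0=D,\qquad e_j=t^{m_j}X_j\quad(1\leq j\leq d).
\]
Let $\V$ be the module of combinations of $e_0,\dots,e_d$ with analytic coefficients. It contains $t^\ell Y$ for every analytic vector field $Y$ on $\R^d$, and it is closed under Lie brackets. For a function $w$, possibly vector valued, we write
\[
Jw=(w,\ e_aw,\ e_ae_bw)_{0\leq a,b\leq d}.
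\]

A metric $g_0$ on $\{t>0\}$ is \emph{adapted} if the matrix $g_0(e_a,e_b)$ is analytic and positive definite up to $t=0$. By the Koszul formula, its connection and curvature then have analytic coefficients in the frame $e_a$.

For small $\delta\in(0,1)$ let $Z=Z_\delta=\{0<t<\delta,\ |x|<\delta\}$. For $y=(t,x)\in Z$ let $Q_y$ be the image of the affine chart
\[
(u_0,\dots,u_d)\mapsto\Big(t(1+u_0),\ x+\sum_{j\geq1}u_jt^{m_j}X_j(x)\Big),\qquad |u|<\tfrac12 .
\]
In these charts the coefficient matrix of the frame $e_a$, its inverse, and their derivatives of each order are bounded independently of $y$. Indeed, $X_j$ varies by $O(t)$ on $Q_y$, and the weights differ by at most one. Measuring H\"older norms in these charts, we define
\[
\|f\|_\nu=\sup_{y\in Z}\ t(y)^{-\nu}\|f\|_{C^{1/2}(Q_y\cap Z)}.
\]
For vector valued $f$ we add the norms of the components. We have
\begin{equation}\label{alg}
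\|fh\|_\nu\leq\|f\|_0\|h\|_\nu,\qquad \|f\|_0\leq\delta^\nu\|f\|_\nu\quad(\nu\geq0).
\end{equation}
The sets $Q_y\cap Z$ are convex, so $\|f\|_0\leq C\|f\|_{C^1(\overline Z)}$. For the same reason, if $f$ vanishes on $\pt Z\cap\{t>0\}$, then extending it by zero does not increase its H\"older norm on $Q_y$.

The next lemma will be used to bound truncated sums.

\begin{lem}\label{lem-cont}
Let $\Phi\geq0$ be continuous on $[0,\infty)$ with $\Phi(0)=0$. Suppose that $\Phi(\tau)\leq C(\tau+\Phi(\tau)^2)$ whenever $\tau\leq\epsilon$ and $\Phi(\tau)\leq\epsilon$. Then $\Phi(\tau)\leq2C\tau$ on an interval $[0,\tau_*]$, where $\tau_*>0$ depends only on $C$ and $\epsilon$.
\end{lem}
\begin{proof}
Let $\epsilon'=\min\{\epsilon,1/(2C)\}$ and $\tau_*=\min\{\epsilon,\epsilon'/(4C)\}$. If $\tau\leq\tau_*$ and $\Phi(\tau)\leq\epsilon'$, then $\Phi(\tau)\leq2C\tau\leq\epsilon'/2$. By continuity $\Phi$ never reaches $\epsilon'$ on $[0,\tau_*]$.
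\end{proof}

Finally, we recall Nagumo's inequality. Let $\omega(x)$ be the distance, in the maximum norm, to the boundary of a polydisc in $\C^d$. For holomorphic $f$ and $j\geq1$, Cauchy's estimate on a disc of radius $\omega(x)/(j+1)$ gives
\begin{equation}\label{nagumo}
\sup\omega^{j+1}|\pt_{x^i}f|\leq e(j+1)\sup\omega^j|f|.
\end{equation}

\section{Criterion for a boundary expansion to converge}\label{sec:crit}

In this section we show that a solution of a Fuchsian system is the sum of its expansion, provided that it is holomorphic in $x$ uniformly as $t\to0$. Convergence results of this type are well known (see \cite{KL,Kic,HJ}). We prove the version that we need. Write
\[
Ev=(v,\ Dv,\ D^2v),\qquad E'v=(t\pt_xv,\ t\pt_xDv,\ t^2\pt_x^2v),
\]
and consider the system
\begin{equation}\label{fuchs}
P(D)v=G[v]:=G(t,x,Ev,E'v).
\end{equation}
We assume that $P(D)$ is diagonal, with entries $(D-\lambda)(D-\lambda')$ for integers $\lambda\neq\lambda'$ which may depend on the entry. We also assume that $G(t,x,q,q')$ is holomorphic near the origin and that
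\begin{equation}\label{Gcond}
G(0,x,q,0)=O(|q|^2).
\end{equation}
A \emph{term of weight $j$} is $t^j$ times a polynomial in $\log t$ whose coefficients are holomorphic in $x$. Its \emph{degree} is the degree of this polynomial. We write $[f]_j$ for the term of weight $j$ in the expansion of $f$.

\begin{prop}\label{prop-crit}
Let $v$ solve \eqref{fuchs} for small $t>0$ and for $x$ in a ball about $0\in\C^d$. Suppose that $v$ is smooth, holomorphic in $x$, and satisfies $Ev=O(t^{3/2})$ uniformly. Then, for small $t$ and $x$,
\[
v=\sum_{j\geq2}f_j,\qquad f_j=t^j\sum_{k<j}v_{jk}(x)(\log t)^k,
\]
where the $v_{jk}$ are holomorphic near $0$ and $|v_{jk}|\leq C^j$ there. Moreover,
\begin{equation}\label{rec}
P(D)f_j=\big[G[S_{j-1}]\big]_j,\qquad\text{where }S_{j-1}=f_2+\dots+f_{j-1}.
\end{equation}
\end{prop}

\begin{proof}
We first construct the expansion, then prove that it converges, and finally show that its sum is $v$. After shrinking the ball, we may assume that $G$ is defined for all $x$ in it.

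\emph{Step 1.} We claim that there are terms $f_j$ of weight $j$ such that, for every $N\geq1$,
\begin{equation}\label{asym}
E(v-S_N)=O(t^{N+1/2})
\end{equation}
locally uniformly in $x$. This holds for $N=1$ with $S_1=0$. Assume it for $N$. Cauchy's estimate gives $E'(v-S_N)=O(t^{N+3/2})$. By \eqref{Gcond}, we have $\pt_qG=O(t)$ on the segment between the arguments of $G[v]$ and $G[S_N]$. Hence $G[v]-G[S_N]=O(t^{N+3/2})$. It follows that $P(D)v$ is a finite sum of terms plus $O(t^{N+3/2})$.

Suppose that $(D-\lambda)w=O(t^\nu)$ with $\nu\notin\mathbb Z$. Integrating from $0$ if $\lambda<\nu$, and from a fixed positive $t$ if $\lambda>\nu$, gives $w=c(x)t^\lambda+O(t^\nu)$. Here $c$ is holomorphic if $w$ is. Also, $D-\lambda$ maps the space of terms of each weight onto itself. Applying these facts twice, we find that $v$ differs from a finite sum of terms by a function $w$ with $Ew=O(t^{N+3/2})$. Terms of weight greater than $N+1$ can be absorbed in $w$, and by \eqref{asym} the terms of weight at most $N$ are those of $S_N$. This proves the claim, and \eqref{rec} follows by comparing terms.

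If $f_i$ has degree less than $i$ for all $i<j$, then \eqref{Gcond} shows that the right side of \eqref{rec} has degree at most $j-2$. Since $\lambda\neq\lambda'$, solving \eqref{rec} raises the degree by at most one. Thus $f_j$ has degree less than $j$ for all $j$.

\emph{Step 2.} Fix a polydisc about $0$, of radius less than $1$, whose closure lies in the ball. For a term $f=t^j\sum_kc_k(x)(\log t)^k$ put
\[
|f|_j=\sum_k2^k\sup\omega^j|c_k|.
\]
Then $|fh|_{i+j}\leq|f|_i|h|_j$ and $|t|_1\leq1$. By \eqref{nagumo}, $|t\pt_{x^i}f|_{j+1}\leq e(j+1)|f|_j$. If $f$ has degree at most $j$, then $|(D-j)f|_j\leq\frac j2|f|_j$. Therefore $|Df_j|_j\leq2j|f_j|_j$, and there is $j_0$ such that
\[
j^2|f_j|_j\leq16\,|P(D)f_j|_j\qquad\text{for }j\geq j_0 .
\]

Define $\Phi_N(\tau)=\sum_{j=2}^Nj^2|f_j|_j\tau^j$ for $\tau\geq 0$. When $\tau\leq1$, the bounds above give
\[
\sum_j\big|[ES_N]_j\big|_j\tau^j\leq C\Phi_N,\qquad \sum_j\big|[E'S_N]_j\big|_j\tau^j\leq C\tau\Phi_N .
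\]
By \eqref{Gcond}, we may replace $S_{j-1}$ by $S_N$ in \eqref{rec} for $j\leq N$. Expand $G$ as a power series in $(t,q,q')$ and bound its coefficients by Cauchy's estimates. Each monomial is divisible by $t$, or by a component of $q'$, or by two components of $q$. The finitely many $j<j_0$ contribute at most $C\tau$ to $\Phi_N$. We obtain
\[
\Phi_N\leq C(\tau+\Phi_N^2)
\]
whenever $\tau$ and $\Phi_N$ are small, with constants independent of $N$. Lemma \ref{lem-cont} gives $|f_j|_j\leq C^j$, and so $|v_{jk}|\leq C^j$ on a smaller polydisc. The series $\tilde v=\sum f_j$ therefore converges for small $t$ and can be differentiated term by term. It solves \eqref{fuchs} by \eqref{rec}.

\emph{Step 3.} Let $w=v-\tilde v$, on a polydisc smaller than the last one and for $0<t\leq\delta$. By \eqref{asym}, $Ew=O(t^j)$ for every $j$. Hence the numbers
\[
M_j=\sup\,(\omega/t)^j\big(j^2|w|+j|Dw|+|D^2w|\big)
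\]
are finite, where $\omega$ now refers to the new polydisc. Subtracting the equations for $v$ and $\tilde v$ gives
\[
|P(D)w|\leq Ct|Ew|+C|E'w|.
\]
On functions which vanish to infinite order at $t=0$, the operator $D-\lambda$ is inverted by integrating from $0$. For $j>\lambda$ this inverse has norm at most $1/(j-\lambda)$ with respect to $\sup t^{-j}|\cdot|$. Using this twice, and then \eqref{nagumo}, we have for all large $j$
\[
M_j\leq C\sup\,(\omega/t)^j|P(D)w|\leq C\delta M_j+C(M_{j-1}+M_{j-2}),
\]
where $C$ is independent of $j$ and $\delta$. Choose $\delta$ so that $C\delta\leq\frac12$. Then $M_j\leq C_1^j$ for some $C_1$. Letting $j\to\infty$ shows that $w=0$ wherever $C_1t<\omega(x)$.
\end{proof}

\section{Einstein metrics and degenerate elliptic equations}\label{sec:eqs}

We now put the two geometric problems in a common form. Let $v$ be a smooth vector valued solution, on some $Z_{\delta_0}$, of a system
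\begin{equation}\label{main-eq}
\F(y,Jv)=0.
\end{equation}
We call $v$ \emph{admissible with exponent} $\mu\geq\ell$ if the following conditions hold.
\begin{itemize}
\item[(A1)] $\F(y,p)$ is real analytic near $(0,0)$, the function $\F(y,0)$ is divisible by $t^{\lceil\mu\rceil}$, and $\|Jv\|_\mu<\infty$.
\item[(A2)] The linearization of \eqref{main-eq} at $v=0$ is $L_0=\Delta+B$. Here $\Delta=\tr\nabla^2$ is the Laplacian of an adapted metric and of a connection preserving the Euclidean norm, and $B$ is an endomorphism.
\item[(A3)] There are constants $c\in\R$, $c_0>0$ and $\nu<\mu-\ell$ such that, near the origin, $\langle Bw,w\rangle\leq c|w|^2$ and
\[
(\Delta+c)t^\nu\leq-c_0t^\nu,\qquad(\Delta+c)t^\mu\leq-c_0t^\mu .
\]
\end{itemize}

\subsection{The Cheng--Yau metric}
Assume the hypotheses of Theorem \ref{thm-CY}. For a defining function $\rho$, the function
\[
\mathcal M(\rho)=\rho^{n+1}\det\big((-\log\rho)_{i\bar j}\big)
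\]
is a polynomial in $\rho$ and its first two derivatives. Fefferman \cite{Fef} showed that there is a defining function with $\mathcal M(\rho)=1+O(\rho^{n+1})$, unique modulo $O(\rho^{n+2})$. It is obtained from any given defining function in finitely many steps, each of which is local and preserves real analyticity. We fix such a $\rho$, real analytic near $o$, and set
\[
v=\phi+\log\rho,\qquad t=\rho^{1/2}.
\]
Choose real analytic coordinates $(\rho,x)$ centred at $o$. We are in case (C), with $d=2n-1$ and with $H$ the complex tangent distribution of $\pt\Omega$. By \eqref{LM} and Fefferman's uniqueness statement, $v$ and all its derivatives with respect to $\rho\pt_\rho$ and $\pt_x$ are $O(\rho^{n+1}|\log\rho|)$.

\begin{lem}\label{lem-CY}
The function $v$ is admissible with exponent $3$. It also solves a system \eqref{fuchs}, satisfying \eqref{Gcond}, with $P(D)=(D+2)(D-2n-2)$.
\end{lem}

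\begin{proof}
Let $g_0$ be the K\"ahler metric with potential $-\log\rho$. Then \eqref{CY} becomes
\begin{equation}\label{MA}
\F:=\log\det\big(I+g_0^{-1}\pt\bar\pt v\big)-(n+1)v+\log\mathcal M(\rho)=0 .
\end{equation}
If $W$ is a real analytic vector field near $o\in\C^n$, then $t^2W\in\V$. If moreover $W$ is tangent to $H$ along $\pt\Omega$, then its components along $\pt_\rho$ and $X_d$ are divisible by $t^2$, and so $tW\in\V$. Fields of these two kinds generate $\V$.

Choose a real analytic frame $W_1,\dots,W_n$ of type $(1,0)$ with $W_\alpha\rho=0$ for $\alpha<n$ and $W_n\rho=1$. By the previous paragraph, the fields $tW_\alpha$ ($\alpha<n$) and $t^2W_n$, together with their conjugates, form a basis of $\V\otimes\C$. In this basis the Hermitian matrix of $g_0=-\pt\bar\pt\rho/\rho+\pt\rho\otimes\bar\pt\rho/\rho^2$ is
\[
\begin{pmatrix}-\rho_{\alpha\bar\beta}&-t\rho_{\alpha\bar n}\\-t\rho_{n\bar\beta}&1-t^2\rho_{n\bar n}\end{pmatrix},
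\]
where $\rho_{a\bar b}=\pt\bar\pt\rho(W_a,\overline W_b)$. By strict pseudoconvexity, $g_0$ is adapted. Since $\pt\bar\pt v$ is the Hermitian part of the Hessian of $v$, its components are linear in $Jv$ with analytic coefficients. Together with $\log\mathcal M(\rho)=O(t^{2n+2})$ and the bounds on $v$ above, this gives (A1).

We have $L_0=\Delta-(n+1)$, where $\Delta=g_0^{i\bar j}\pt_i\pt_{\bar j}$ is the Laplacian of a constant multiple of $g_0$. This is (A2). Next, $\Delta(-\log\rho)=n$ and $|\pt\log\rho|^2_{g_0}=1+O(t)$, so
\begin{equation}\label{ind}
L_0t^\lambda=\Big(\tfrac14(\lambda+2)(\lambda-2n-2)+O(t)\Big)t^\lambda .
\end{equation}
Hence (A3) holds with $c=-(n+1)$, $\nu=0$ and $\mu=3$.

Finally, $Jv$ is a linear function of $(Ev,E'v)$ with analytic coefficients. By \eqref{ind}, the part of $4\F$ which is linear in $Ev$ reduces to $P(D)v$ at $t=0$. Thus $G=P(D)v-4\F$ satisfies \eqref{Gcond}.
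\end{proof}

\subsection{Poincar\'e--Einstein metrics}
Assume the hypotheses of Theorem \ref{thm-PE}. On a collar $[0,R)\times\pt M$ put $h=t^{-2}(dt^2+\gamma)$. Near $o$ this is an adapted metric in case (R), with $d=n$.

We use the following gauge theorem of \cite[\S\S3--4]{CDLS}. For each $\alpha\in(0,1)$ there is a diffeomorphism between collars, at least $C^1$ up to the boundary and equal to the identity on it, which carries $g$ to a metric $\tilde g$ with two properties:
\begin{itemize}
\item the identity map from $\tilde g$ to $h$ is harmonic;
\item $\tilde g-h$ belongs to $t^{1+\alpha}C^{1,\alpha}$, where norms are measured using $h$.
\end{itemize}
The diffeomorphism is harmonic, so it is smooth in the interior. We take $\alpha=3/4$, and we let $v$ be the vector of components of $\tilde g-h$ in an analytic $h$-orthonormal basis of $\V$.

\begin{lem}\label{lem-PE}
If $n\geq4$, then $v$ is admissible with exponent $7/4$.
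\end{lem}

\begin{proof}
The harmonic map condition says that the DeTurck vector field $W^k=\tilde g^{ij}(\Gamma(\tilde g)-\Gamma(h))^k_{ij}$ vanishes. Therefore
\[
\F:=-2\big(\Ric(\tilde g)+n\tilde g\big)+\mathcal L_W\tilde g=0 .
\]
With $\nabla$ the connection of $h$, the left side is $\tilde g^{ab}\nabla_a\nabla_bv$ plus a real analytic function of $(y,v,\nabla v)$. The curvature tensor of $h$ differs by $O(t^2)$ from that of constant curvature $-1$, so $\F(y,0)$ is divisible by $t^2$. The interior Schauder estimate in the charts $Q_y$ now improves the $C^{1,3/4}$ bound on $v$ to $\|Jv\|_{7/4}<\infty$. This proves (A1).

The linearization of $\F$ is given by the Lichnerowicz Laplacian (see \cite{GL}):
\[
L_0w=\Delta w+2w-2(\tr_hw)h+O(t^2)\,w .
\]
So (A2) holds, and $\langle Bw,w\rangle\leq\frac{21}{10}|w|^2$ near the origin. Also $\Delta t^\lambda=-\lambda(n-\lambda)t^\lambda$. For $n\geq4$ and $\lambda\in\{\frac23,\frac74\}$ we have $\lambda(n-\lambda)\geq\frac{20}9>\frac{21}{10}$. Thus (A3) holds with $\nu=\frac23<\frac74-1$.
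\end{proof}

\section{Tangential real analyticity}\label{sec:tang}

In this section $v$ is admissible with exponent $\mu$. We prove \eqref{key}, and we deduce that $v$ extends holomorphically in $x$ to a neighbourhood which does not shrink as $t\to0$.

\subsection{Linear estimate}
Let $Lw=\pt_p\F(y,Jv)\,Jw$ be the linearization of \eqref{main-eq} at $v$. The following estimate uses the maximum principle in the manner of Graham and Lee \cite{GL}.

\begin{lem}\label{lem-lin}
If $\delta$ is small enough, there is a constant $K$ with the following property. Suppose that $w$ is $C^3$ on $\{t>0\}$ and vanishes outside $Z_\delta$, that $w=O(t^{\mu-\ell})$, and that $\|Lw\|_\mu<\infty$. Then
\[
\|Jw\|_\mu\leq K\|Lw\|_\mu .
\]
\end{lem}

\begin{proof}
The constants in this proof do not depend on $\delta$. By (A1), the coefficients of $L-L_0$ are bounded in $\|\cdot\|_\mu$. So for small $\delta$ the operator $L$ is uniformly elliptic in the charts $Q_y$, with uniformly H\"older coefficients. The interior Schauder estimate for elliptic systems \cite{DN} gives
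\begin{equation}\label{schauder}
\|Jw\|_\lambda\leq C\big(\|Lw\|_\lambda+\sup t^{-\lambda}|w|\big)\qquad\text{for }\lambda=\mu-\ell,\ \mu .
\end{equation}
Taking $\lambda=\mu-\ell\geq0$ shows that $\|Jw\|_0<\infty$. Hence
\[
\Lambda:=\sup t^{-\mu}|L_0w|\leq\|Lw\|_\mu+C\|Jw\|_0<\infty .
\]

Where $w\neq0$, Kato's inequality and (A3) give
\begin{equation}\label{kato}
(\Delta+c)|w|\geq-\Lambda t^\mu .
\end{equation}
For $\epsilon>0$ let $\beta=c_0^{-1}\Lambda t^\mu+\epsilon t^\nu$, so that $(\Delta+c)\beta<-\Lambda t^\mu$. Since $\nu<\mu-\ell$, the ratio $|w|/\beta$ tends to zero on all of $\pt Z$. Suppose that its maximum $m$ is at least $1$. At a maximum point we have $|w|=m\beta$ and $\Delta|w|\leq m\Delta\beta$. Then $(\Delta+c)|w|<-\Lambda t^\mu$ there, which contradicts \eqref{kato}. Thus $|w|\leq\beta$, and letting $\epsilon\to0$ gives $|w|\leq c_0^{-1}\Lambda t^\mu$.

Now \eqref{schauder} with $\lambda=\mu$ shows that $\|Jw\|_\mu$ is finite. Using \eqref{alg}, it also gives
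\[
\|Jw\|_\mu\leq C\|Lw\|_\mu+C\delta^\mu\|Jw\|_\mu .
\]
The last term can be absorbed when $\delta$ is small.
\end{proof}

From now on we fix $\delta$ as in Lemma \ref{lem-lin}. We take it so small that the frame is analytic near $\overline Z$ and that, for some $r_0>0$, we have $|Jv|\leq r_0$ on $Z$ while $\F$ is holomorphic near $\overline Z\times\{|p|\leq4r_0\}$. In the rest of this section, ``analytic'' means real analytic near $\overline Z$, and constants may depend on $\delta$.

\subsection{Commutator formula}
We next construct the vector fields in \eqref{key}.

\begin{lem}\label{lem-Y}
There are real analytic vector fields $Y_1,\dots,Y_d$ near $\{|x|\leq\delta\}$ which vanish to fourth order on $\{|x|=\delta\}$ and satisfy $Y_j(0)=\pt/\pt x^j$. In case \textup{(C)} they can be chosen to preserve $H$.
\end{lem}

\begin{proof}
In case (R) take $Y_j=(1-|x|^2/\delta^2)^4\,\pt/\pt x^j$. In case (C) let $\theta$ be an analytic contact form for $H$, with Reeb field $T$. For a function $f$, let $Y_f=fT+Y'$, where $Y'\in H$ is determined by $d\theta(Y',\cdot)|_H=-df|_H$. By Cartan's formula $\mathcal L_{Y_f}\theta$ vanishes on $H$, so $Y_f$ preserves $H$.

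Take $f=(1-|x|^2/\delta^2)^5f_1$ with $f_1$ affine. Since $Y_f$ is linear in the $1$-jet of $f$, it vanishes to fourth order on the sphere. The $1$-jet of $f$ at $0$ is arbitrary and $d\theta|_H$ is nondegenerate, so $Y_f(0)$ can be any vector.
\end{proof}

\begin{rem}
This is where the contact condition is essential. Suppose instead that $H=\ker dx^d$. The last component of a vector field preserving $H$ then depends only on $x^d$, so it cannot vanish on the sphere without vanishing at the centre.
\end{rem}

Put $\zeta=(1-t^2/\delta^2)^4$. For $a=(a_0,\dots,a_d)\in\R^{d+1}$ define
\begin{equation}\label{V}
V=V_a=\zeta\Big(a_0\big(1-|x|^2/\delta^2\big)^4D+\sum_{j=1}^da_jY_j\Big).
\end{equation}
This field is analytic, and it vanishes to fourth order on $\pt Z\cap\{t>0\}$. Moreover $t^\ell V\in\V$, and $Vt$ is divisible by $t$. Its flow $\Psi_\tau$ therefore preserves $Z$. For small complex $\tau$, the map $\Psi_\tau$ is holomorphic on a complex neighbourhood of $\overline Z$, and $t\circ\Psi_\tau$ is divisible by $t$. All bounds below are uniform in $|a|\leq1$.

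\begin{lem}\label{lem-comm}
We have $[V,\V]\subset\V$. Consequently there is a matrix $A(\tau,y)$, holomorphic near $\{0\}\times\overline Z$ and with $A(0,y)=I$, such that
\begin{equation}\label{comm}
(Jw)\circ\Psi_\tau=A(\tau,\cdot)\,J(w\circ\Psi_\tau)
\end{equation}
for all smooth $w$ on $Z$ and all small real $\tau$.
\end{lem}

\begin{proof}
The first summand in \eqref{V} lies in $\V$, so it is enough to consider $\zeta Y$ with $Y=Y_i$. We have $[\zeta Y,e_0]=-t\zeta'Y$, which lies in $\V$ because $t\zeta'$ is divisible by $t^2$. For $j\geq1$ we have $[\zeta Y,e_j]=\zeta t^{m_j}[Y,X_j]$. This lies in $\V$ if $m_j=\ell$. Otherwise we are in case (C) and $X_j\in H$. Then $[Y,X_j]\in H$, and the bracket again lies in $\V$.

Write $[V,e_i]=\sum_jc_{ij}e_j$. Then
\[
\pt_\tau\Psi_\tau^*e_i=\sum_j(c_{ij}\circ\Psi_\tau)\,\Psi_\tau^*e_j .
\]
This is a linear ordinary differential equation with holomorphic coefficients. Hence $\Psi_\tau^*e_i=\sum_jU_{ij}(\tau,y)e_j$, where $U$ is holomorphic and $U(0,y)=I$. In other words, $(e_iw)\circ\Psi_\tau=\sum_jU_{ij}\,e_j(w\circ\Psi_\tau)$. Applying this identity twice gives \eqref{comm}.
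\end{proof}

\subsection{Main derivative estimate}

\begin{thm}\label{thm-main}
There are $\tau_*>0$ and $C$ such that, for all $N$ and all $|a|\leq1$,
\[
\sum_{k=0}^N\frac{\tau_*^k}{k!}\,\|J(V_a^kv)\|_\mu\leq C .
\]
\end{thm}

\begin{proof}
Set $v_k=V^kv/k!$. These are the Taylor coefficients of $v\circ\Psi_\tau$ at $\tau=0$. For $k\geq1$, the function $v_k$ is $V$ applied to a smooth function, so it vanishes to fourth order on $\pt Z\cap\{t>0\}$. Its extension by zero is therefore $C^3$ on $\{t>0\}$.

Define
\[
\mathcal G(\tau,y,p)=\F\big(\Psi_\tau(y),A(\tau,y)p\big).
\]
This function is holomorphic and bounded for small $\tau$, for $y$ near $\overline Z$, and for $|p|\leq2r_0$. By \eqref{main-eq} and \eqref{comm},
\begin{equation}\label{pulled}
\mathcal G\big(\tau,y,J(v\circ\Psi_\tau)\big)=0 .
\end{equation}
Expand $\mathcal G$ about $\tau=0$ and $p=Jv(y)$, using multi-indices $\beta$:
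\[
\mathcal G(\tau,y,Jv+q)=\sum_{i,\beta}\mathcal G_{i\beta}(y)\,\tau^iq^\beta .
\]
Cauchy's estimates and $\|Jv\|_0<\infty$ give the first of the bounds
\begin{equation}\label{coeff}
\|\mathcal G_{i\beta}\|_0\leq CR^{i+|\beta|},\qquad\|\mathcal G_{i0}\|_\mu\leq CR^i ,
\end{equation}
for some $R$. For the second, note that by (A1) we can write
\[
\mathcal G=t^{\lceil\mu\rceil}\mathcal G'(\tau,y)+\mathcal G''(\tau,y,p)\,p
\]
with $\mathcal G'$ and $\mathcal G''$ holomorphic, and that $\|Jv\|_\mu<\infty$.

We have $\mathcal G_{00}=0$, and the terms with $i=0$ and $|\beta|=1$ form the operator $L$. Taking the coefficient of $\tau^k$ in \eqref{pulled}, we obtain for $k\geq1$
\begin{equation}\label{Lvk}
Lv_k=-\,\text{coefficient of }\tau^k\text{ in }\sum_{i\geq1\text{ or }|\beta|\geq2}\mathcal G_{i\beta}\,\tau^i\Big(\sum_{j\geq1}\tau^jJv_j\Big)^\beta .
\end{equation}
The right side is a finite sum which involves only $v_1,\dots,v_{k-1}$.

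Suppose that $\|Jv_j\|_\mu<\infty$ for $0\leq j<k$. Then $\|Lv_k\|_\mu<\infty$ by \eqref{alg}, \eqref{coeff} and \eqref{Lvk}. Since $t^\ell V\in\V$, we also have $v_k=Vv_{k-1}/k=O(t^{\mu-\ell})$. So Lemma \ref{lem-lin} applies to $v_k$. By induction, for all $k\geq1$,
\begin{equation}\label{vk}
\|Jv_k\|_\mu\leq K\|Lv_k\|_\mu<\infty .
\end{equation}

Now let
\[
\Phi_N(\tau)=\sum_{k=1}^N\tau^k\|Jv_k\|_\mu .
\]
Multiply \eqref{vk} by $\tau^k$ and sum over $1\leq k\leq N$. We estimate the products in \eqref{Lvk} by \eqref{alg} and \eqref{coeff}. The weight $\mu$ is placed on $\mathcal G_{i0}$ when $\beta=0$, and on one factor $Jv_j$ otherwise. If $R\tau\leq\frac12$ and $R\Phi_N\leq\frac12$, this gives
\[
\Phi_N\leq KC\sum_{i\geq1\text{ or }l\geq2}(R\tau)^i(R\Phi_N)^l\leq C'(\tau+\Phi_N^2).
\]
The constants do not depend on $N$ or $a$, and $\Phi_N$ is a polynomial with $\Phi_N(0)=0$. The result follows from Lemma \ref{lem-cont}.
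\end{proof}

\subsection{Holomorphic extension}

\begin{prop}\label{prop-hol}
There are $s_0\in\R$ and $\epsilon>0$ such that $v(e^s,x)$ extends holomorphically to
\[
\Pi=\{(s,x)\in\C\times\C^d:\ \re s<s_0,\ |\im s|<\epsilon,\ |x|<\epsilon\}.
\]
The extension and each of its derivatives are $O(e^{\mu\re s})$ on $\Pi$.
\end{prop}

\begin{proof}
For $0<t\leq\delta/2$ and small real $a$, let $\Theta_t(a)$ be the image of $(t,0)$ under the time one flow of $V_a$. The $t$-coordinate stays comparable to its initial value along this flow. Theorem \ref{thm-main} gives $|V_a^kv|\leq Ck!(|a|/\tau_*)^kt^\mu$ there, so Taylor's formula yields
\[
v(\Theta_t(a))=\sum_{k\geq0}P_k(a),\qquad P_k(a)=\frac1{k!}(V_a^kv)(t,0).
\]
Each $P_k$ is a homogeneous polynomial of degree $k$, and $|P_k(a)|\leq Ct^\mu(|a|/\tau_*)^k$ for real $a$. By polarization, the same bound holds for complex $a$ after multiplying by $(2e)^k$. So $v\circ\Theta_t$ extends holomorphically to a ball independent of $t$, on which it is $O(t^\mu)$.

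Express $\Theta_t(a)$ in the coordinates $(s-\log t,x)$. By \eqref{V} it is then real analytic in $(t,a)$ for $t\in[0,\delta/2]$, and its differential at $a=0$ is $\zeta(t)I$. The inverse function theorem therefore applies uniformly in $t$. It follows that $v$ extends holomorphically to a ball of fixed radius about $(\log t,0)$, with the bound $Ct^\mu$.

Two such extensions agree on the intersection of their balls, since they agree at its real points. The union of the balls contains a set of the form $\Pi$. After shrinking $\Pi$, Cauchy's estimates bound the derivatives.
\end{proof}

\section{Convergence and unique continuation}\label{sec:conv}

\subsection{The Cheng--Yau metric}

\begin{proof}[Proof of Theorem \ref{thm-CY}]
By Lemma \ref{lem-CY} and Proposition \ref{prop-hol}, the function $v=\phi+\log\rho$ is holomorphic in $x$ on a fixed ball, and $Ev=O(t^3)$ there. The equation \eqref{fuchs} continues to hold for complex $x$ by the identity theorem. So Proposition \ref{prop-crit} applies, and $v=\sum f_j$ near $o$.

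It remains to see which terms occur. If $S$ is a finite sum of terms of positive even weight, then
\[
\F[S]=\log\Big(\rho^{n+1}\det\big((S-\log\rho)_{i\bar j}\big)\Big)-(n+1)S
\]
has an expansion in integer powers of $\rho=t^2$ and $\log\rho$. The roots of $P$ are even, so \eqref{rec} and induction give $f_j=0$ for odd $j$.

The only positive root of $P$ is $2n+2$. Thus $f_j$ has degree zero for $j<2n+2$, and degree at most one for $j=2n+2$. For larger $j$, solving \eqref{rec} does not raise the degree. Since weights and degrees both add under multiplication, $f_j$ has degree at most $j/(2n+2)$ for all $j$. Therefore
\[
v=\sum_{i,k\geq0}c_{ik}(x)\,\rho^i(\rho^{n+1}\log\rho)^k,
\]
where the $c_{ik}$ are holomorphic and $|c_{ik}|\leq C^{i+k+1}$ on a fixed neighbourhood of $0$. Since $e^{-\phi}=\rho e^{-v}$, this proves the theorem for our choice of $\rho$.

Any other real analytic defining function is $\rho'=u\rho$, with $u$ positive and real analytic. Then $\rho^{n+1}\log\rho$ is a real analytic function of $z$ and $\rho'^{\,n+1}\log\rho'$, which gives the general case.
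\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-CY}]
We use the same $\rho$ for both domains. By \eqref{rec}, the two expansions agree below weight $2n+2$, and in that weight they differ by an element of the kernel of $P(D)$. Hence
\[
\phi-\phi'=b(x)\rho^{n+1}+O(\rho^{n+3/2})
\]
with $b$ real analytic. Evaluating at $\rho=|x|^{2m}$ and using the hypothesis gives $b=O(|x|^m)$ for every $m$, so $b=0$. Then \eqref{rec} shows that all the terms agree, and so $\phi=\phi'$ in $\Omega$ near $o$.

Let $U$ be the component of $\Omega\cap\Omega'$ which contains the points of $\Omega$ near $o$. Both functions are real analytic \cite{Mor}, so they agree on $U$. At each point of $\pt U$ one of them tends to $+\infty$, and hence both do. Thus $\pt U\subset\pt\Omega\cap\pt\Omega'$, and connectedness gives $\Omega=U=\Omega'$.
\end{proof}

\subsection{Poincar\'e--Einstein metrics}
Here we must first pass from the harmonic map gauge to the normal form \eqref{FG}. Let $\mu=7/4$.

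\begin{lem}\label{lem-normal}
Under the hypotheses of Theorem \ref{thm-PE}, the family $g_r(x)$ in \eqref{FG} extends holomorphically in $(\log r,x)$ to a set of the form $\Pi$. On this set $g_r-\gamma$ and each of its derivatives are $O(|r|^\mu)$.
\end{lem}

\begin{proof}
By Lemma \ref{lem-PE}, Proposition \ref{prop-hol} applies to $\tilde g=ds^2+e^{-2s}\gamma+v$. Let $(p,\xi)$ be the momenta dual to $(s,x)$. The Hamiltonian of the geodesic flow of $\tilde g$ is
\[
\mathcal H=\tfrac12p^2+\mathcal H_1(s,x,p,\xi).
\]
After shrinking $\Pi$, the function $\mathcal H_1$ is holomorphic for $(s,x)\in\Pi$ and $|p-1|,|\xi|<1$. Since $\mu<2$, it is $O(e^{\mu\re s})$ there. The same bound holds for its derivatives on a smaller set.

We look for solutions of Hamilton's equations of the form
\[
(s,x,p,\xi)=(\sigma+\alpha,\ z+\beta,\ 1+\kappa,\ \xi),
\]
where $\sigma$ is the time and $\alpha,\beta,\kappa,\xi$ are functions of $(\sigma,z)$ which tend to zero as $\re\sigma\to-\infty$. Let $\mathcal I$ denote integration in $\sigma$ from $-\infty$ along horizontal lines. The equations become
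\begin{align*}
\alpha&=\mathcal I\pt_p\mathcal H_1-\mathcal I^2\pt_s\mathcal H_1,&\beta&=\mathcal I\pt_\xi\mathcal H_1,\\
\kappa&=-\mathcal I\pt_s\mathcal H_1,&\xi&=-\mathcal I\pt_x\mathcal H_1 .
\end{align*}
Consider a small ball in the space of bounded holomorphic functions on a smaller set $\Pi'$ of the same form as $\Pi$. If $\re\sigma<\sigma_0$ on $\Pi'$, then the right sides have norm and Lipschitz constant $O(e^{\mu\sigma_0})$ on this ball. For $\sigma_0$ sufficiently negative they define a contraction. The fixed point is holomorphic and is real at real points. After shrinking $\Pi'$, it and its derivatives are $O(e^{\mu\re\sigma})$.

Put $\Gamma(\sigma,z)=(\sigma+\alpha,z+\beta)$ and $r=e^\sigma$. In the coordinates $(t,x)$ this is the map $(r,z)\mapsto(re^\alpha,z+\beta)$. Since $\mu>1$, it is a $C^1$ diffeomorphism up to the boundary near $o$, and it is the identity on the boundary.

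The energy $\mathcal H$ is conserved and tends to $\frac12$, so the $\sigma$-curves are unit speed geodesics. By the first variation formula,
\[
\tilde g(\pt_\sigma\Gamma,\pt_{z^i}\Gamma)=p\,\pt_{z^i}\alpha+\xi\cdot\pt_{z^i}(z+\beta)
\]
is independent of $\sigma$. It tends to zero as $\sigma\to-\infty$, so it vanishes. Hence $\Gamma^*\tilde g=r^{-2}(dr^2+g_r)$, where
\[
(g_r)_{ij}=e^{2\sigma}\tilde g(\pt_{z^i}\Gamma,\pt_{z^j}\Gamma)=\gamma_{ij}(z)+O(|r|^\mu)
\]
is holomorphic on $\Pi'$. Cauchy's estimates bound the derivatives.

Finally, we check that these are the coordinates of \eqref{FG}. Let $r$ and $r'$ come from two such normal forms for $\gamma$, both $C^1$ up to the boundary. Then $r'/r\to1$ at the boundary, and both $\log r$ and $\log r'$ have unit gradient. So $\log(r'/r)$ is nondecreasing as we follow a gradient line of $\log r$ towards the boundary, which gives $r'\leq r$ near $o$. By symmetry $r'=r$. The remaining coordinates also agree, since they are constant along the gradient lines and coincide on the boundary.
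\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-PE}]
We now write $D=r\pt_r$ and $v=g_r-\gamma$. Two components of the Einstein equation for \eqref{FG} (see \cite{FG}) are
\begin{gather}
D^2v-nDv-\tr(Dv)\,g_r-Dv\,g_r^{-1}Dv+\tfrac12\tr(Dv)\,Dv=2r^2\Ric(g_r),\label{ein1}\\
\tr(D^2v-2Dv)=\tfrac12|Dv|^2,\label{ein2}
\end{gather}
where traces and norms are taken using $g_r$.

Choose a real analytic $\gamma$-orthonormal frame, and split $v$ into its trace-free and pure trace parts with respect to $\gamma$. Then \eqref{ein1} has the form \eqref{fuchs} with $t=r$. The entries of $P(D)$ are $D(D-n)$ on the trace-free part and $D(D-2n)$ on the trace. Condition \eqref{Gcond} holds because $r^2\Ric(g_r)$ is a real analytic function of $(r,x,v,r\pt_xv,r^2\pt_x^2v)$ which vanishes when $r$ and the last two arguments vanish. By Lemma \ref{lem-normal} and Proposition \ref{prop-crit}, $v$ is the sum of a convergent series $\sum f_j$.

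By \eqref{rec}, the terms $f_j$ with $j<n$ have degree zero and are determined by $\gamma$. The term $f_n$ has degree at most one, and it is determined by $\gamma$ and $g_{(n)}$.

For $j>n$, the trace-free part of $f_j$ is determined by \eqref{rec}. Its trace is determined by \eqref{ein2}, which expresses $D(D-2)\tr_\gamma f_j$ through products of terms of lower weight. Neither step raises the degree. By induction $f_j$ has degree at most $j/n$, so the series is a convergent power series in $r$ and $r^n\log r$.

Now suppose that $n$ is odd. Since \eqref{ein1} involves only even powers of $r$, we have $f_j=0$ for odd $j<n$, and the right side of \eqref{rec} vanishes for $j=n$. So $f_n$ has degree zero, and hence so does every $f_j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-PE}]
By Theorem \ref{thm-PE}, the tensors $g_{(n)}$ and $g'_{(n)}$ are real analytic on the connected manifold $\pt M$, so they are equal. The preceding proof shows that $\gamma$ and $g_{(n)}$ determine every term of the expansion. By convergence and the compactness of $\pt M$, we have $g_r=g'_r$ for all small $r$.
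\end{proof}

\begin{thebibliography}{99}
\bibitem{And1} M. T. Anderson, \emph{Boundary regularity, uniqueness and non-uniqueness for AH Einstein metrics on 4-manifolds}, Adv. Math. 179 (2003), 205--249.
\bibitem{And2} M. T. Anderson, \emph{Einstein metrics with prescribed conformal infinity on 4-manifolds}, Geom. Funct. Anal. 18 (2008), 305--366.
\bibitem{AH} M. T. Anderson and M. Herzlich, \emph{Unique continuation results for Ricci curvature and applications}, J. Geom. Phys. 58 (2008), 179--207.
\bibitem{Ang} S. B. Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990), 91--107.
\bibitem{Ban} S. Bando, \emph{Real analyticity of solutions of Hamilton's equation}, Math. Z. 195 (1987), 93--97.
\bibitem{Biq} O. Biquard, \emph{Continuation unique \`a partir de l'infini conforme pour les m\'etriques d'Einstein}, Math. Res. Lett. 15 (2008), 1091--1099.
\bibitem{CY} S.-Y. Cheng and S.-T. Yau, \emph{On the existence of a complete K\"ahler metric on non-compact complex manifolds and the regularity of Fefferman's equation}, Comm. Pure Appl. Math. 33 (1980), 507--544.
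\bibitem{CDLS} P. T. Chru\'sciel, E. Delay, J. M. Lee and D. N. Skinner, \emph{Boundary regularity of conformally compact Einstein metrics}, J. Differential Geom. 69 (2005), 111--136.
\bibitem{DN} A. Douglis and L. Nirenberg, \emph{Interior estimates for elliptic systems of partial differential equations}, Comm. Pure Appl. Math. 8 (1955), 503--538.
\bibitem{EPS} J. Escher, J. Pr\"uss and G. Simonett, \emph{A new approach to the regularity of solutions for parabolic equations}, in Evolution Equations, Dekker, New York, 2003, 167--190.
\bibitem{Fef} C. Fefferman, \emph{Monge--Amp\`ere equations, the Bergman kernel, and geometry of pseudoconvex domains}, Ann. of Math. 103 (1976), 395--416.
\bibitem{FG} C. Fefferman and C. R. Graham, \emph{The Ambient Metric}, Ann. of Math. Stud. 178, Princeton University Press, 2012.
\bibitem{GL} C. R. Graham and J. M. Lee, \emph{Einstein metrics with prescribed conformal infinity on the ball}, Adv. Math. 87 (1991), 186--225.
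\bibitem{HJ} Q. Han and X. Jiang, \emph{Asymptotics and convergence for the complex Monge--Amp\`ere equation}, arXiv:1806.05371.
\bibitem{Hel} D. W. Helliwell, \emph{Boundary regularity for conformally compact Einstein metrics in even dimensions}, Comm. Partial Differential Equations 33 (2008), 842--880.
\bibitem{Kic} S. Kichenassamy, \emph{On a conjecture of Fefferman and Graham}, Adv. Math. 184 (2004), 268--288.
\bibitem{KL} S. Kichenassamy and W. Littman, \emph{Blow-up surfaces for nonlinear wave equations, I and II}, Comm. Partial Differential Equations 18 (1993), 431--452 and 1869--1899.
\bibitem{Kot} B. Kotschwar, \emph{A local version of Bando's theorem on the real-analyticity of solutions to the Ricci flow}, Bull. Lond. Math. Soc. 45 (2013), 153--158.
\bibitem{LM} J. Lee and R. Melrose, \emph{Boundary behaviour of the complex Monge--Amp\`ere equation}, Acta Math. 148 (1982), 159--192.
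\bibitem{LW} J. D. Lotay and Y. Wei, \emph{Laplacian flow for closed $\mathrm G_2$ structures: real analyticity}, Comm. Anal. Geom. 27 (2019), 73--109.
\bibitem{Mor} C. B. Morrey, \emph{On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations, I}, Amer. J. Math. 80 (1958), 198--218.
\bibitem{Ren} A. D. Rendall, \emph{Asymptotics of solutions of the Einstein equations with positive cosmological constant}, Ann. Henri Poincar\'e 5 (2004), 1041--1064.
\bibitem{Tar} D. S. Tartakoff, \emph{The local real analyticity of solutions to $\Box_b$ and the $\bar\partial$-Neumann problem}, Acta Math. 145 (1980), 177--204.
\bibitem{Tre} F. Treves, \emph{Analytic hypo-ellipticity of a class of pseudodifferential operators with double characteristics and applications to the $\bar\partial$-Neumann problem}, Comm. Partial Differential Equations 3 (1978), 475--642.
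\end{thebibliography}
\end{document}
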